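\documentclass{amsart}
\usepackage{amsmath,amssymb,bm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fB}{\mathfrak{B}}

\title[Boundary magnetization of the critical Potts model]{Exact boundary magnetization and boundary cluster sizes in the critical planar Potts model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the boundary magnetization of the critical $q$-state Potts model on the square-lattice half-plane in a boundary field, for all $1\le q\le4$. This extends the critical case of the McCoy--Wu solution of the Ising model. We also find the exact law of the number of boundary vertices in the random cluster of a boundary vertex. Both answers are one-dimensional integrals of elementary functions. The law has a power tail for $q<4$ and a stretched exponential tail for $q=4$, and its mean is $(q+2\sqrt q)/(q-2)$ for $q>2$. The proof identifies the leading eigenvalue of a transfer matrix with a reflecting boundary, at every width, by means of boundary Bethe vectors.
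\end{abstract}

\maketitle

\section{Introduction}

The planar Ising model can be solved in a magnetic field if the field acts only on the boundary. This was done by McCoy and Wu \cite{MW} with free fermions, and at the critical point they found a singularity $h^2\log h$ in the boundary free energy. For the $q$-state Potts model the corresponding exponents were predicted by Cardy \cite{Ca}; see also \cite{AOS} for $q=3$. The Potts model is not free-fermionic. To our knowledge no formula for its boundary magnetization has been proved beyond the Ising case, and the problem includes the two other spin models with a continuous transition, $q=3$ and $q=4$.

We recall the setting. Let $\mathbb H=\Z\times\Z_{\ge0}$, with boundary $\partial\mathbb H=\Z\times\{0\}$. On a finite rectangle $R\subset\mathbb H$ the self-dual random-cluster measure $\phi_R$ with free boundary conditions gives an edge set $\omega$ the weight
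\[
\sqrt q^{\,|\omega|}\,q^{\#\{\text{clusters of }\omega\}}.
\]
For $q\ge1$ it is critical, and it increases to a measure $\phi$ as $R\uparrow\mathbb H$ \cite{Gr}. For integer $q$ it represents the Potts model at $\e^\beta=1+\sqrt q$. We study two quantities. The first is the probability $m(h)$ that a boundary spin has colour $1$ when each boundary spin of that colour gains a factor $\e^h$. The second is the law under $\phi$ of
\[
S=\#\{x\in\partial\mathbb H \mid x\leftrightarrow0\}.
\]

The integrable structure behind these questions is well known. The surface free energy in zero field was calculated in \cite{OB}. Boundary weights are described by the blob algebra \cite{MS,JS}, which carries solutions of the reflection equation \cite{DM}. Its Bethe equations were derived in \cite{dGP}, and in \cite{CGS,CGJS} by applying Sklyanin's method \cite{Sk} to a chain with a Verma module at one end. The closest earlier formulas that we know are the boundary free energies of loop models in \cite{PTC}. They are Fourier integrals of the same kind as \eqref{fourierF} below, and were obtained from inversion relations under analyticity assumptions. For $q=1$, related contact statistics on strips are the subject of conjectures in \cite{dG}.

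On the rigorous side, continuity of the transition for $1\le q\le4$ was proved in \cite{DST}. Recent work gives bulk exponents at $q=4$ \cite{CDH} and conformal scaling limits of interfaces for $1\le q\le4$ \cite{OA}. Those results concern large scales, and do not determine $m(h)$ or the probabilities $\phi(S=k)$.

\subsection{Summary of main results}
Put $\sqrt q=2\cos\gamma$ with $0\le\gamma\le\pi/3$. We prove that for every $k\ge1$
\begin{equation}\label{intro-law}
\phi(S=k)=\frac{\sin2\gamma}{2\gamma}\int_0^\infty f''(t)
\left(\frac{\cosh(2\gamma t/\pi)-\cos(\gamma/2)}{\cosh(2\gamma t/\pi)-\cos(3\gamma/2)}\right)^{k}\dd t,
\end{equation}
where
\begin{equation}\label{fdef}
f(t)=\log\frac{\sqrt2\cosh t+1}{\sqrt2\cosh t-1}.
\end{equation}
At $q=4$ the limit $\gamma\to0$ is understood. It follows that $\phi(S=k)$ is asymptotic to an explicit multiple of $k^{-\pi/(2\gamma)}$ for $q<4$, and that it decays like $\exp(-\frac32(\pi^2k)^{1/3})$ for $q=4$. We also obtain the sum rule
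\[
\sum_{x\in\partial\mathbb H}\phi(0\leftrightarrow x)=\frac{q+2\sqrt q}{q-2},\qquad 2<q\le4.
\]
A similar integral gives $m(h)$ for all $h>0$. In particular, the boundary free energy of the three-state model has a singularity $h^3\log h$ with an explicit amplitude. Theorem \ref{thm:main} contains the precise statements.

Both results come from one free energy. We mark boundary vertices at random and change the weight of the clusters that contain a mark. One value of the new weight is the Potts model in a field, and the derivative at the unchanged weight is a generating function of $S$. To compute this free energy we prove that real Bethe roots give the Perron--Frobenius eigenvalue at every width, and then find the term of order one in its logarithm. The plan of continuing in a parameter and then proving condensation of roots goes back to Yang and Yang \cite{YY}; for periodic chains see \cite{Ko,DKKMT}. The versions needed here are proved in full.

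\subsection{Open problems}
Our free energy formula holds for all $0<q<4$, but the passage to the half-plane measure uses monotonicity. We do not know how to prove \eqref{intro-law} in the half-plane for $q<1$. It would also be interesting to find the joint law of $S$ and the diameter of the cluster.

\subsection{Outline}
Section \ref{sec:data} sets up the transfer matrix and its Bethe equations. The main theorem is stated in Section \ref{sec:main} and proved for $q<4$ in Section \ref{sec:proof}. Section \ref{sec:four} treats $q=4$. In Appendix \ref{app} we show that real solutions of the Bethe equations do give eigenvalues.

\section{The blob algebra and integrable data}\label{sec:data}

In this section $0<\gamma<\pi/2$ and $0<a<\pi-\gamma$. We put
\begin{equation}\label{params}
n=2\cos\gamma,\qquad \tilde n=\frac{\sin(a+\gamma)}{\sin a},\qquad q=n^2,\qquad \tilde q=n\tilde n .
\end{equation}
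Thus $\tilde q=q$ for $a=\gamma$, and $\tilde q=1$ for $a=\pi-2\gamma$.

\subsection{The blob algebra}
The algebra $\fB_N$ has generators $b,e_1,\dots,e_{N-1}$ and relations
\[
e_j^2=ne_j,\qquad e_je_{j\pm1}e_j=e_j,\qquad b^2=b,\qquad e_1be_1=\tilde ne_1 .
\]
Moreover $[e_i,e_j]=0$ for $|i-j|\ge2$, and $[b,e_j]=0$ for $j\ge2$. It has a basis of planar diagrams on $N$ strands, in which $b$ places a blob on the first strand \cite{MS}. Closed loops have weight $\tilde n$ if they carry a blob, and $n$ otherwise.

From now on $N=2L$. Let $E=e_1e_3\cdots e_{N-1}$, and let $W=E\fB_N$ be the right ideal that it generates, with its basis of diagrams. Eigenvalues of elements of $\fB_N$ always refer to right multiplication on $W$.

\subsection{The transfer matrix}
For $x>0$ and $0<w<1$ define $T=T_{\rm o}T_{\rm e}$ by
\[
T_{\rm o}=\prod_{j=1}^{L}(1+xe_{2j-1}),\qquad
T_{\rm e}=\bigl(w+(1-w)b\bigr)\prod_{j=1}^{L-1}(1+xe_{2j}).
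\]
Let $R_{M,L}=\{1,\dots,M\}\times\{0,\dots,L-1\}$. For a cluster $C$ write $k(C)=|C\cap\partial\mathbb H|$, and set
\[
Z_{M,L}(\tilde q,w)=\sum_{\omega}n^{|\omega|}\prod_{C}\Bigl(q\,w^{k(C)}+\tilde q\,(1-w^{k(C)})\Bigr).
\]
The sum is over the edge sets of $R_{M,L}$, and the product is over their clusters.

\begin{lem}\label{lem:PF}
The matrix of $T$ is nonnegative and primitive, so its spectral radius $\rho$ is an algebraically simple eigenvalue. For $x=1$,
\[
\lim_{M\to\infty}M^{-1}\log Z_{M,L}(\tilde q,w)=L\log n+\log\rho .
\]
\end{lem}

\begin{proof}
The generators have nonnegative matrices, and $T$ dominates a positive multiple of each of $1$, $b$ and $e_j$. Every basis element of $W$ is a positive multiple of $E$ times a word in the generators. Every basis element times $E$ is a positive multiple of $E$. Hence $T$ is primitive.

Draw the loops on the medial lattice that separate $\omega$ from its dual, with row $j-1$ lying between the strands $2j-1$ and $2j$. Open vertical edges correspond to $e_{2j}$, and closed horizontal edges to $e_{2j-1}$. By Euler's formula $n^{|\omega|}q^{\#\text{clusters}}=n^{ML+\#\text{loops}}$. The outer loop of a cluster $C$ passes below the bottom row $k(C)$ times, and the other loops never do. Inserting $w+(1-w)b$ at each passage gives this loop the weight $nw^{k(C)}+\tilde n(1-w^{k(C)})$. Therefore, for $x=1$,
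\[
ET_{\rm e}T^{M-1}E=n^{-ML}Z_{M,L}(\tilde q,w)\,E .
\]
The limit follows from the Perron--Frobenius theorem.
\end{proof}

\subsection{R- and K-matrices}
For a parameter $z$ let
\[
R_j(u)=\sin(\gamma-u)+\sin(u)\,e_j,\qquad K(u)=z+\cos(a+2u)+2\sin a\,\sin(2u)\,b .
\]
The $R_j$ satisfy the Yang--Baxter equation, and $K$ satisfies the reflection equation
\begin{equation}\label{RE}
R_1(u-u')K(u)R_1(u+u')K(u')=K(u')R_1(u+u')K(u)R_1(u-u'),
\end{equation}
see \cite{DM,dGP}. Reversal of words exchanges the two sides of \eqref{RE}. To verify it one therefore only has to check that $e_1b$ and $be_1$ have equal coefficients on the left.

Given $t_1,\dots,t_N\in\C$, define elements $\cU_j(u)\in\fB_{j+1}$ by
\[
\cU_0(u)=K(u),\qquad \cU_j(u)=R_j(u-t_j)\,\cU_{j-1}(u)\,R_j(u+t_j).
\]
They again satisfy the reflection equation. The double-row transfer matrix $\cT(u)\in\fB_N$ is obtained from $\cU_N(u)$ by closing the last strand.

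Now fix $0<u_0<\gamma/2$, and choose $x$ and $z$ so that
\begin{equation}\label{xz}
x=\frac{\sin2u_0}{\sin(\gamma-2u_0)},\qquad w=\frac{z+\cos(a+2u_0)}{z+\cos(a-2u_0)} .
\end{equation}
Then $z>-\cos(a+2u_0)$. The isotropic value $x=1$ corresponds to $u_0=\gamma/4$.

\begin{lem}\label{lem:special}
If $\sin^2t_j=\sin^2u_0$ for all $j$, then $\cT(u_0)$ is conjugate to $\kappa T$, where
\[
\kappa=\sin(2\gamma-2u_0)\,\sin^N\!\gamma\;\sin^{N-1}(\gamma-2u_0)\,\bigl(z+\cos(a-2u_0)\bigr).
\]
\end{lem}

\begin{proof}
We may take $t_j=\pm u_0$. Of the two factors $R_j$, one is then $R_j(0)=\sin\gamma$ and the other is $R_j(2u_0)=\sin(\gamma-2u_0)(1+xe_j)$. Also $K(u_0)=(z+\cos(a-2u_0))(w+(1-w)b)$. Closing the last strand replaces $R_N(2u_0)$ by $\sin(2\gamma-2u_0)$. So $\kappa^{-1}\cT(u_0)$ is the product of the factors of $T$ in some order. These factors are invertible, and only neighbours in the list $b,e_1,e_2,\dots$ fail to commute. As for Coxeter elements, all orders give conjugate products.
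\end{proof}

\subsection{Bethe equations}
For $0<c<\pi/2$ put $\theta_c(y)=2\arctan(\tanh y/\tan c)$, so that
\[
\e^{\ii\theta_c(y)}=\frac{\sin(c+\ii y)}{\sin(c-\ii y)},\qquad \theta_c'(y)=\frac{2\sin2c}{\cosh2y-\cos2c}.
\]
This function is odd and increasing, is concave for $y\ge0$, and tends to $\pi-2c$. It decreases with $c$ when $y>0$. Assume that
\begin{equation}\label{zcond}
z+\cos(a-\gamma)>0 .
\end{equation}
Then $\iota(y)=2\arg\bigl(z+\cosh(2y+\ii(a-\gamma))\bigr)$, with the principal argument, is smooth and odd. It tends to $2(a-\gamma)$, and it vanishes identically if $a=\gamma$. For $\bm v=(v_1,\dots,v_L)\in\R^L$ define
\begin{equation}\label{xi}
\begin{aligned}
\xi(y)={}&2L\bigl(\theta_{\gamma/2-u_0}(y)+\theta_{\gamma/2+u_0}(y)\bigr)+\theta_\gamma(2y)-\iota(y)\\
&-\sum_{k=1}^L\bigl(\theta_\gamma(y-v_k)+\theta_\gamma(y+v_k)\bigr).
\end{aligned}
\end{equation}
The Bethe equations that we use are
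\begin{equation}\label{BE}
0<v_1<\dots<v_L,\qquad \xi(v_j)=2\pi j\quad(1\le j\le L).
\end{equation}

\begin{prop}\label{prop:eigen}
Assume \eqref{xz} and \eqref{zcond}. For every solution of \eqref{BE},
\[
\rho(\bm v):=\prod_{j=1}^L\frac{\cosh2v_j-\cos(\gamma+2u_0)}{\cosh2v_j-\cos(\gamma-2u_0)}
\]
is an eigenvalue of $T$.
\end{prop}

The proof is in Appendix \ref{app}.

\section{Integral formulas for boundary observables}\label{sec:main}

\subsection{Marked clusters}
Sample $\omega$ from $\phi_R$, where $R=R_{M,L}$, and mark each vertex of the bottom row independently with probability $1-w$. Let $X$ be the number of clusters that contain a mark. Then
\[
\mathbb E\bigl[(\tilde q/q)^X\bigr]=Z_{M,L}(\tilde q,w)/Z_{M,L}(q,w).
\]
We define
\begin{equation}\label{Fdef}
F(\tilde q,w)=\lim_{L\to\infty}\lim_{M\to\infty}\frac1M\log\mathbb E\bigl[(\tilde q/q)^X\bigr].
\end{equation}

\subsection{The boundary field}
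Let $q\ge1$ and $h\ge0$. The partition function in a boundary field is
\[
Z_R(h)=\sum_\omega\sqrt q^{\,|\omega|}\prod_C\bigl(q-1+\e^{hk(C)}\bigr).
\]
For integer $q$ this is the critical Potts partition function with a factor $\e^h$ for each bottom spin of colour $1$. For all $q\ge1$ it comes from the random-cluster measure $\mu_{R,h}$ in which a ghost vertex $\mathfrak g$ is joined to each bottom vertex by an edge of weight $\e^h-1$. We have
\begin{equation}\label{mdef}
\partial_h\log Z_R(h)=\sum_{x\in R\cap\partial\mathbb H}m_{R,x}(h),\qquad
m_{R,x}(h)=\frac1q+\frac{q-1}q\,\mu_{R,h}(x\leftrightarrow\mathfrak g).
\end{equation}
For integer $q$, $m_{R,x}(h)$ is the probability that $x$ has colour $1$. It increases with $R$ and with $h$, by the standard comparison inequalities \cite[Ch.~3--4]{Gr}. With $\Lambda_j^+=[-j,j]\times[0,j]$ we put
\[
m(h)=\lim_{j\to\infty}m_{\Lambda_j^+,0}(h),\qquad \Phi(h)=\int_0^hm(h')\,\dd h' .
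\]

\subsection{Main result}
Let $f$ be as in \eqref{fdef}, so that $f'(t)=-2\sqrt2\sinh t/\cosh2t$. For $\gamma>0$ put
\[
\nu=\frac\pi{2\gamma},\qquad \zeta(t)=\frac{\cosh(t/\nu)-\cos(\gamma/2)}{\cosh(t/\nu)-\cos(3\gamma/2)},
\]
\[
B_1=4\sin\gamma\,\sin\tfrac\gamma2,\qquad B_2=4\sin2\gamma\,\sin\tfrac\gamma2 .
\]
For $\gamma=0$ put $\zeta(t)=(16t^2+\pi^2)/(16t^2+9\pi^2)$, and read $\sin(2\gamma)/(2\gamma)$ as $1$.

\begin{thm}\label{thm:main}
\begin{enumerate}
\item[{\bf a.}] Let $0<q<4$ and $0<w<1$. Let $\tilde q$ be given by \eqref{params} with $\gamma/2<a<\pi-\gamma$. Then the limit \eqref{Fdef} exists, and
\begin{equation}\label{Fformula}
F(\tilde q,w)=\frac1\pi\int_0^\infty f'(t)\,\arg\Bigl(z+\cosh\bigl(t/\nu+\ii(a-\gamma)\bigr)\Bigr)\dd t,
\end{equation}
where $z=\bigl(w\cos(a-\gamma/2)-\cos(a+\gamma/2)\bigr)/(1-w)$.

\item[{\bf b.}] Let $1\le q\le4$. For all $k\ge1$,
\[
\phi(S=k)=\frac{\sin2\gamma}{2\gamma}\int_0^\infty f''(t)\,\zeta(t)^k\,\dd t .
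\]

\item[{\bf c.}] As $k\to\infty$,
\[
\phi(S=k)\sim
\begin{cases}
\dfrac{\sqrt2\,\Gamma(\nu+1)\sin2\gamma}{\gamma}\,(B_1k)^{-\nu},&1\le q<4,\\[9pt]
4\sqrt{\pi/3}\;(\pi^2k)^{1/6}\exp\bigl(-\tfrac32(\pi^2k)^{1/3}\bigr),&q=4 .
\end{cases}
\]
The mean of $S$ is infinite for $1\le q\le2$, and equals $(q+2\sqrt q)/(q-2)$ for $2<q\le4$.

\item[{\bf d.}] Let $1\le q\le4$ and $h>0$. Then $m(h)=\Phi'(h)$, and
\[
\Phi(h)=h+\frac1\pi\int_0^\infty f'(t)\arg J(t,h)\,\dd t,
\]
where
\[
J(t,h)=
\begin{cases}
\cos\dfrac{3\gamma}2+\dfrac{B_2}{2(\e^h-1)}-\cosh\Bigl(\dfrac t\nu-3\ii\gamma\Bigr),&q<4,\\[9pt]
\dfrac{27}{16}+\dfrac1{\e^h-1}-\dfrac{t^2}{\pi^2}+\dfrac{3\ii t}\pi,&q=4 .
\end{cases}
\]

\item[{\bf e.}] Let $1\le q<4$. There is a polynomial $\Pi$ of degree less than $\nu$ such that, as $h\downarrow0$,
\[
\Phi(h)-\Pi(h)=
\begin{cases}
-2\sqrt2\,\cot(\pi\nu)\,(h/B_2)^\nu+o(h^\nu),&\nu\notin\Z,\\[3pt]
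\dfrac{2\sqrt2}\pi\,(h/B_2)^\nu\log(1/h)+O(h^\nu),&\nu\in\Z .
\end{cases}
\]
\end{enumerate}
\end{thm}

\begin{rema}
We have $\nu=1/(1-x_s)$, where $x_s=1-2\gamma/\pi$ is the boundary spin dimension predicted in \cite{Ca}. The Ising model has $\nu=2$, and part {\bf e} recovers the logarithm of \cite{MW}. The three-state model has $\nu=3$ and $B_2=(3\sqrt2-\sqrt6)/2$. The mean of $S$ is $3+2\sqrt3$ for $q=3$, and $4$ for $q=4$.
\end{rema}

\section{Proof of the main results}\label{sec:proof}

Throughout this section $q<4$.

\subsection{The leading eigenvalue}
We use Browder's theorem \cite{Br} in the following form. Let $D\subset\R^L$ be compact and convex, and let $\Xi:[0,1]\times D\to D$ be continuous. Then the set $\{(s,\bm v)\mid\Xi(s,\bm v)=\bm v\}$ has a connected subset that meets both $\{0\}\times D$ and $\{1\}\times D$.

\begin{prop}\label{prop:leading}
Let $u_0=\gamma/4$, $\gamma/2<a<\pi-\gamma$ and $0<w<1$. For every $L\ge1$ there is a solution of \eqref{BE} with $\rho(\bm v)=\rho$.
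\end{prop}

\begin{proof}
Keep $w$ fixed, and move the pair $(u_0,a)$ along the polygonal path
\[
(\gamma/2-\delta,\gamma)\longrightarrow(\gamma/4,\gamma)\longrightarrow(\gamma/4,a),
\]
with $x$ and $z$ given by \eqref{xz}. Here $\delta>0$ is small. Condition \eqref{zcond} holds on the first segment because $z>-1$. It holds on the second because $|a-\gamma|<a+\gamma/2<\pi$.

\emph{Step 1: the starting point.} We claim that if $\delta$ is small, then $\rho(\bm v)=\rho$ for every solution of \eqref{BE} at the start of the path. Constants in this step depend only on $\gamma$ and $L$.

Here $\iota=0$. In $\xi(v_L)$ the term $k=L$ of the sum cancels $\theta_\gamma(2v_L)$. By concavity each other term is at most $2\theta_\gamma(v_L)$. Since $\theta_{\gamma-\delta}(v_L)\ge\theta_\gamma(v_L)$, the last Bethe equation gives
\[
\theta_\gamma(v_L)\le L\bigl(\pi-\theta_\delta(v_L)\bigr)\le\frac{2L\tan\delta}{\tanh v_L}.
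\]
Thus $v_L^2=O(\delta)$. For $j<L$ the $j$th equation now gives $2L\theta_\delta(v_j)\le2\pi(L-1)+O(\sqrt\delta)$, so $v_j=O(\delta)$. It follows that $\rho(\bm v)\ge c\,\delta^{1-2L}\ge c'x^{N-1}$.

On the other hand, $x\to\infty$ as $\delta\to0$, and $x^{1-N}T$ tends to
\[
E\,(w+(1-w)b)\,e_2e_4\cdots e_{N-2}.
\]
This has rank at most one, since $WE=\C E$. So all eigenvalues of $T$ but one are $o(x^{N-1})$. By Proposition \ref{prop:eigen}, $\rho(\bm v)$ is the remaining one, which proves the claim. Fix such a $\delta$.

\emph{Step 2: a connected family of solutions.} For $0\le v_1\le\dots\le v_L$ we have
\[
\xi(v_L)\ge2L\bigl(\theta_{\gamma/2-u_0}+\theta_{\gamma/2+u_0}\bigr)(v_L)-\iota(v_L)-2(L-1)(\pi-2\gamma).
\]
As $v_L\to\infty$ the right side tends to $2\pi L+2(\pi-\gamma-a)$, uniformly along the path. Hence there is $V>1$ such that $\xi(v_L)>2\pi L$ whenever $v_L\ge V-1$. On the simplex $D=\{0\le v_1\le\dots\le v_L\le V\}$ define
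\[
\Xi_j(\bm v)=v_j-\varepsilon\bigl(\xi(v_j)-2\pi j\bigr).
\]
Take $\varepsilon>0$ so small that $y\mapsto y-\varepsilon\xi(y)$ is increasing on $[0,V]$ and $|\Xi_L-v_L|\le1$, for all $\bm v\in D$ and all points of the path. As $\xi(0)=0$, we get $0<\Xi_1<\dots<\Xi_L\le V$. So $\Xi$ maps $D$ to itself, and its fixed points solve \eqref{BE}. Browder's theorem yields a connected set $\Sigma$ of solutions that joins the two ends of the path.

\emph{Step 3.} On $\Sigma$ the function $\rho(\bm v)$ is continuous, and it is always an eigenvalue of $T$. Since $\rho$ is a simple eigenvalue, the subset of $\Sigma$ where $\rho(\bm v)=\rho$ is open as well as closed. It is nonempty by Step 1, so it is all of $\Sigma$.
\end{proof}

\subsection{Wide strips}
We prove part {\bf a}. Let $u_0=\gamma/4$, and let $\bm v$ be as in Proposition \ref{prop:leading}. Then $\log\rho=\sum_jU(v_j)$, where
\[
U(y)=\log\frac{\cosh2y-\cos(3\gamma/2)}{\cosh2y-\cos(\gamma/2)}=\int_{\gamma/4}^{3\gamma/4}\theta_c'(y)\,\dd c .
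\]
Put
\[
P=\frac{\theta_\gamma'}{2\pi},\qquad f_\gamma(y)=f(\pi y/\gamma),\qquad
r(y)=\frac{2\sqrt2}\gamma\int_0^y\frac{\cosh(\pi s/\gamma)}{\cosh(2\pi s/\gamma)}\,\dd s .
\]
With the convention $\widehat g(k)=\int_\R\e^{\ii ky}g(y)\,\dd y$, the classical Fourier transforms are
\begin{equation}\label{FT}
\widehat{\theta_c'}=2\pi\frac{\sinh((\frac\pi2-c)k)}{\sinh(\pi k/2)},\qquad
\widehat{r'}=\frac{2\cosh(\gamma k/4)}{\cosh(\gamma k/2)},\qquad
\widehat{f_\gamma}=\frac{2\pi\sinh(\gamma k/4)}{k\cosh(\gamma k/2)} .
\end{equation}
Since $1+\widehat P=2\sinh((\pi-\gamma)k/2)\cosh(\gamma k/2)/\sinh(\pi k/2)$, they give
\begin{equation}\label{dress}
r+P*r=\frac{\theta_{\gamma/4}+\theta_{3\gamma/4}}\pi,\qquad f_\gamma+P*f_\gamma=U .
\end{equation}
They also give $r(\infty)=1$ and $\|P\|_1=1-2\gamma/\pi$.

Let $H$ be the odd function whose value at $y>0$ is the number of roots in $(0,y)$, with a root at $y$ counted as $\frac12$. Put
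\[
G=H-Lr,\qquad \eta(y)=\theta_\gamma(2y)-\iota(y).
\]
The sum in \eqref{xi} equals $2\pi P*H$. Hence \eqref{dress} shows that
\begin{equation}\label{xiG}
\xi=2\pi Lr+\eta-2\pi P*G .
\end{equation}

\begin{lem}\label{lem:condense}
The functions $G$ are bounded uniformly in $L$. As $L\to\infty$,
\[
G+P*G\longrightarrow\frac\eta{2\pi}-\frac12
\]
in the weak-$*$ topology of $L^\infty(0,\infty)$.
\end{lem}

\begin{proof}
At a root, \eqref{BE} and \eqref{xiG} give
\[
G(v_j)=j-\tfrac12-Lr(v_j)=\frac{\eta(v_j)}{2\pi}-\frac12-(P*G)(v_j).
\]
The function $G$ vanishes at $0$ and at $\infty$, jumps by $1$ at each root, and decreases elsewhere. Therefore
\[
\|G\|_\infty\le\tfrac12+\max_j|G(v_j)|\le1+\frac{\|\eta\|_\infty}{2\pi}+\Bigl(1-\frac{2\gamma}\pi\Bigr)\|G\|_\infty ,
\]
which is the required bound.

Fix $Y>0$. Since $P'$ is integrable, \eqref{xiG} shows that $\xi'/L\to2\pi r'>0$ uniformly on $[0,Y+1]$. For large $L$, therefore, $\xi$ is increasing on this interval. The bound on $G$ also forces a root in $[Y,Y+1]$. By \eqref{BE}, $H=\lfloor\xi/2\pi\rfloor$ almost everywhere on $(0,Y)$. There
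\[
G+P*G-\frac\eta{2\pi}=H-\frac\xi{2\pi}
\]
is minus the fractional part of $\xi/2\pi$. Each period of the fractional part has length $O(1/L)$ and is traversed at asymptotically constant speed. So the weak limit on $(0,Y)$ is $-\frac12$. As $Y$ is arbitrary and the functions are uniformly bounded, the lemma follows.
\end{proof}

Integrate by parts, and use \eqref{dress} and the fact that $U'$ and $G$ are odd. We find
\begin{align*}
\log\rho-L\int_0^\infty U\,\dd r
&=-\int_0^\infty U'G\,\dd y=-\int_0^\infty f_\gamma'\,(G+P*G)\,\dd y\\
&\longrightarrow-\int_0^\infty f_\gamma'\Bigl(\frac\eta{2\pi}-\frac12\Bigr)\dd y .
\end{align*}
Subtract the same formula for $a=\gamma$, where $\iota=0$. By Lemma \ref{lem:PF},
\[
F(\tilde q,w)=\frac1{2\pi}\int_0^\infty f_\gamma'(y)\,\iota(y)\,\dd y .
\]
The substitution $t=\pi y/\gamma$ gives \eqref{Fformula}, and part {\bf a} is proved.

\subsection{The law of $S$}
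Let $1\le q<4$. The function $F_{M,L}(y)=M^{-1}\log\mathbb E[\e^{yX}]$ is convex and vanishes at $0$. For $\varepsilon>0$ this gives
\begin{equation}\label{convex}
-\varepsilon^{-1}F_{M,L}(-\varepsilon)\le M^{-1}\mathbb E[X]\le\varepsilon^{-1}F_{M,L}(\varepsilon).
\end{equation}
Put $g(k)=(1-w^k)/k$ and $g(\infty)=0$. Then $\mathbb E[X]=\sum_x\phi_R[g(k(C_x))]$, where $x$ runs over the bottom row and $C_x$ is its cluster. Since $g$ is decreasing and at most $1$, monotonicity in the domain gives, for $j<L$,
\[
\phi[g(S)]\le M^{-1}\mathbb E[X]\le\phi_{\Lambda_j^+}[g(S)]+2j/M .
\]
Each event $\{S\ge k\}$ is an increasing union of local increasing events, so $\phi_{\Lambda_j^+}[g(S)]\to\phi[g(S)]$.

The right side of \eqref{Fformula} is differentiable in $a$ at $a=\gamma$, which is an interior point of its range. Letting $M$, $L$ and $j$ tend to infinity in this order, and then $\varepsilon\to0$, we obtain from \eqref{convex} that $\phi[g(S)]=\partial F/\partial\log\tilde q$ at $\tilde q=q$. At $a=\gamma$ we have $\partial_a\log\tilde q=-1/\sin2\gamma$. The dependence of $z$ on $a$ does not contribute, because there the argument vanishes for all $z$. Hence
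\begin{equation}\label{gen}
\sum_{k\ge1}\phi(S=k)\frac{1-w^k}k=-\frac{\sin2\gamma}\pi\int_0^\infty f'(t)\,\frac{\sinh(t/\nu)}{z+\cosh(t/\nu)}\,\dd t,
\end{equation}
with $z=(w\cos\frac\gamma2-\cos\frac{3\gamma}2)/(1-w)$. From the definition of $\zeta$,
\[
\frac{\sinh(t/\nu)}{z+\cosh(t/\nu)}=\frac{\nu\,(1-w)\,\zeta'}{(1-\zeta)(1-w\zeta)}
=\nu\sum_{k\ge1}\frac{1-w^k}k\,(\zeta^k)' .
\]
All terms are nonnegative, so we may integrate termwise in \eqref{gen} and compare coefficients of $w^k$. One integration by parts, with $f'(0)=0$, proves part {\bf b}.

\subsection{Tail and mean}
As $t\to\infty$ we have $f''(t)\sim2\sqrt2\,\e^{-t}$ and $-\log\zeta(t)\sim B_1\e^{-t/\nu}$. Bounded $t$ contribute an amount that is exponentially small in $k$. The substitution $s=B_1\e^{-t/\nu}$ and Watson's lemma give
\[
\int_0^\infty f''\zeta^k\,\dd t\sim2\sqrt2\,\Gamma(\nu+1)(B_1k)^{-\nu}.
\]
This is the tail in part {\bf c}. In particular the mean is infinite if $\nu\le2$, that is, if $q\le2$.

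Let $q>2$. Write $c_j=\cos(j\gamma/2)$ and $Y=\cosh(t/\nu)$. Then
\begin{equation}\label{mean}
\phi[S]=\frac{\sin2\gamma}{2\gamma}\int_0^\infty f''\,\frac{\zeta}{(1-\zeta)^2}\,\dd t,\qquad
\frac{\zeta}{(1-\zeta)^2}=\frac{(Y-c_1)(Y-c_3)}{(c_1-c_3)^2}.
\end{equation}
By \eqref{FT} and analytic continuation,
\[
\int_0^\infty f''(t)\cosh(\beta t)\,\dd t=\frac{\pi\beta\sin(\pi\beta/4)}{\cos(\pi\beta/2)},\qquad 0\le\beta<1 .
\]
Apply this with $\beta=0,1/\nu,2/\nu$. Since $c_1+c_3=2\cos\gamma\cos\frac\gamma2$, the integral of $f''\cdot(Y-c_1)(Y-c_3)$ equals $4\gamma\sin^3\gamma/\cos2\gamma$. Since $c_1-c_3=2\sin\gamma\sin\frac\gamma2$, we conclude that
\[
\phi[S]=\frac{2\cos\gamma\,(1+\cos\gamma)}{\cos2\gamma}=\frac{q+2\sqrt q}{q-2}.
\]
As a check, the same calculation with $\zeta/(1-\zeta)$ shows that the probabilities in part {\bf b} sum to $1$.

\subsection{The magnetization}
For $R=R_{M,L}$ and $w=\e^{-h}$ we have $Z_R(h)=\e^{hM}Z_{M,L}(1,w)$. By \eqref{mdef} and monotonicity in the domain, for $j<L$,
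\[
(1-2j/M)\,m_{\Lambda_j^+,0}(h)\le M^{-1}\partial_h\log Z_R(h)\le m(h).
\]
Integrating in $h$ and passing to the limit, we get $\Phi(h)=h+F(1,\e^{-h})$. Part {\bf a} applies with $a=\pi-2\gamma$, because $\gamma\le\pi/3$. It gives
\[
z=\cos\frac{3\gamma}2+\frac{B_2}{2(\e^h-1)}
\]
and the stated formula for $\Phi$. This formula is continuously differentiable for $h>0$. The monotone function $m$ equals $\Phi'$ almost everywhere, and hence everywhere. This proves part {\bf d}.

For small $h$ write $z=\cosh2\vartheta$ with $\vartheta>0$. Then $\e^{-2\vartheta}=h/B_2+O(h^2)$ is analytic at $h=0$. Put $A(y)=\arg(1+\e^{2y+\ii(\pi-3\gamma)})$. The factorization
\[
z+\cosh s=\tfrac12\e^{2\vartheta}(1+\e^{s-2\vartheta})(1+\e^{-s-2\vartheta})
\]
shows that $\iota(y)/2=A(y-\vartheta)-A(-y-\vartheta)$. Hence
\[
\Phi(h)-h=-\frac1\pi\int_\R f_\gamma(y)A'(y-\vartheta)\,\dd y .
\]
Now $A'=\frac12\theta_{3\gamma/2}'$, which is zero if $q=1$. By \eqref{FT},
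\begin{equation}\label{fourierF}
\Phi(h)-h=-\int_\R\frac{\sinh(\gamma k/4)\,\sinh((\pi-3\gamma)k/2)}{k\,\cosh(\gamma k/2)\,\sinh(\pi k/2)}\,\e^{\ii k\vartheta}\,\dd k .
\end{equation}
The integrand decays exponentially in horizontal strips. Move the contour to just above $k=2\ii\nu$; the remaining integral is $o(h^\nu)$.

The poles $k=2\ii l$, with integers $1\le l<\nu$, contribute multiples of $\e^{-2l\vartheta}$. These are analytic in $h$. At $k=2\ii\nu$ we use $\sin((\pi-3\gamma)\nu)=\cos\pi\nu$. If $\nu\notin\Z$, the pole there is at most simple and contributes $-2\sqrt2\cot(\pi\nu)\,\e^{-2\nu\vartheta}$. If $\nu\in\Z$, it is double and contributes $(4\sqrt2\,\vartheta/\pi+O(1))\,\e^{-2\nu\vartheta}$. This proves part {\bf e}.

\section{The four-state model}\label{sec:four}

We obtain the case $q=4$ by letting $q\uparrow4$, and indicate the dependence on $q$ by a superscript. Two results of \cite[Thms.~2--4]{DST} are needed, both at $q=4$.
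\begin{enumerate}
\item[(i)] Under the critical wired measure on $[-j,j]^2$, the probability $\pi_j^q$ that $0$ is connected to the boundary tends to $0$.
\item[(ii)] For each $\alpha>0$, the rectangle $[0,\alpha j]\times[0,j]$ is crossed horizontally with probability at least $c(\alpha)>0$ under the critical free measure on $[-j,(\alpha+1)j]\times[-j,2j]$.
\end{enumerate}

\subsection{The law of $S$}
Condition on the clusters that meet the top or the vertical sides of $\Lambda_j^+$. What remains of $\Lambda_j^+$ carries a free measure on a subgraph. Therefore
\[
\phi^q_{\Lambda_j^+}(S\ge k)\le\phi^q(S\ge k)\le\phi^q_{\Lambda_j^+}(S\ge k)+\pi_j^q .
\]
The bounds are continuous in $q$. By (i), $\phi^q(S\ge k)\to\phi^4(S\ge k)$ as $q\uparrow4$. Part {\bf b} follows by dominated convergence, and so does the value of the mean from \eqref{mean}.

For the tail we use $f''(t)\sim2\sqrt2\,\e^{-t}$ and $\log\zeta(t)=-\pi^2/(2t^2)+O(t^{-4})$. The function $t+\pi^2k/(2t^2)$ has its minimum $3t_*/2$ at $t_*=(\pi^2k)^{1/3}$. Its second derivative there is $3/t_*$, and $kt_*^{-4}\to0$. Laplace's method gives
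\[
\phi(S=k)\sim2\sqrt2\,\sqrt{2\pi t_*/3}\;\e^{-3t_*/2},
\]
which completes part {\bf c}.

\subsection{The magnetization}
Define $\bar m(h)$ like $m(h)$, but with the top and the vertical sides of $\Lambda_j^+$ wired to $\mathfrak g$. Then $m\le\bar m$. As functions of $q$, $m$ is a supremum and $\bar m$ an infimum of continuous functions. Hence
\begin{equation}\label{sandwich}
m^4\le\liminf_{q\uparrow4}m^q\le\limsup_{q\uparrow4}m^q\le\bar m^4 .
\end{equation}

\begin{lem}\label{lem:unique}
For $q=4$ we have $m(h)=\bar m(h)$ for almost every $h>0$.
\end{lem}

\begin{proof}
Let $R=R_{M,L}$, and let $\bar Z_R$ be the partition function with the top and the vertical sides wired to $\mathfrak g$. By \eqref{mdef} and monotonicity,
\[
\partial_h\log(\bar Z_R/Z_R)\ge M(\bar m-m).
\]
Let $Y$ be the number of clusters that meet the top row. Then $\log(\bar Z_R/Z_R)=\log\mu_{R,h}[q^{-Y}]+O(L)$, uniformly in $h$ and $M$. So
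\begin{equation}\label{ratio}
M\int_0^h(\bar m-m)\le\log\frac{\mu_{R,h}[q^{-Y}]}{\mu_{R,0}[q^{-Y}]}+O(L).
\end{equation}

Let $\mathcal E$ be the event that the middle third of $R$ contains an open crossing from the left side to the right side. Suppose that the lowest such crossing is $\Gamma$. Under $\mu_{R,0}$ the edges above $\Gamma$ then have the random-cluster law $\phi^\Gamma$ with $\Gamma$ wired. Moreover $Y=Y_\Gamma$, where $Y_\Gamma$ counts the top clusters with $\Gamma$ wired.

Under $\mu_{R,h}$, without any conditioning, the law of these edges is dominated by $\phi^\Gamma$, and $Y\ge Y_\Gamma$. Since $q^{-Y_\Gamma}$ is increasing, $\mu_{R,h}[q^{-Y}]\le\phi^\Gamma[q^{-Y_\Gamma}]$. Summing over $\Gamma$ gives
\[
\mu_{R,0}[q^{-Y}]\ge\mu_{R,0}(\mathcal E)\,\mu_{R,h}[q^{-Y}] .
\]
By (ii), the FKG inequality and finite energy near the vertical sides, $\mu_{R,0}(\mathcal E)\ge\e^{-C(M/L+L)}$. Divide \eqref{ratio} by $M$, and let $M\to\infty$ and then $L\to\infty$. The integral of the nonnegative function $\bar m-m$ is therefore zero.
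\end{proof}

By \eqref{sandwich} and Lemma \ref{lem:unique}, $\Phi^q(h)\to\Phi^4(h)$ as $q\uparrow4$. The function $J/(2\gamma^2)$ for $q<4$ tends to the function $J$ for $q=4$. Dominated convergence gives the formula for $\Phi^4$, and $m=\Phi'$ follows from monotonicity as before. This completes the proof of Theorem \ref{thm:main}.

\appendix

\section{The boundary Bethe vectors}\label{app}

We prove Proposition \ref{prop:eigen}. The algebraic Bethe ansatz produces a vector that is either an eigenvector or zero. We have to exclude the second case, and to place the eigenvalue in $W$.

\subsection{A highest weight representation}
Let $V=\C^2$ have basis $|{+}\rangle,|{-}\rangle$, and put
\[
\mathsf s=\e^{\ii\gamma/2}|{+}{-}\rangle+\e^{-\ii\gamma/2}|{-}{+}\rangle .
\]
Let $e_j$ act on the factors $j,j+1$ of a tensor power of $V$ as $\mathsf s\,\mathsf s^{\mathsf t}$. Let $V_0$ have basis $h_0,h_1,\dots$. On $V_0\otimes V$ let $b$ fix $h_0\otimes|{+}\rangle$, and let it act on $h_d\otimes|{+}\rangle,\ h_{d-1}\otimes|{-}\rangle$ ($d\ge1$) by the projection
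\[
\begin{pmatrix}\beta_d&\beta_d(1-\beta_d)\\1&1-\beta_d\end{pmatrix},\qquad
\beta_0=1,\quad \e^{\ii\gamma}\beta_d+\e^{-\ii\gamma}(1-\beta_{d+1})=\tilde n .
\]
The recursion is equivalent to $e_1be_1=\tilde ne_1$. So $\fB_j$ acts on $V_0\otimes V^{\otimes j}$. This is an elementary form of the Verma module representation of \cite{CGS,CGJS}.

With respect to the last factor write
\[
\cU_j(u)=\begin{pmatrix}\cA_j&\cB_j\\\cC_j&\cD_j\end{pmatrix},\qquad
\widetilde\cD_j=\sin(2u-\gamma)\,\cD_j+\e^{2\ii u}\sin\gamma\;\cA_j ,
\]
where $\cB_j$ takes $-$ to $+$ in that factor. Then $\cT=\e^{\ii\gamma}\cA_N+\e^{-\ii\gamma}\cD_N$. Put $\Omega_j=h_0\otimes|{+}\rangle^{\otimes j}$ and
\[
p_j(u)=\prod_{i=1}^j(\sin^2u-\sin^2t_i),\qquad \alpha_j(u)=\bigl(z+\cos(a-2u)\bigr)\,p_j(\gamma-u).
\]
We have
\begin{equation}\label{vacuum}
\cC_j\Omega_j=0,\qquad\cA_j\Omega_j=\alpha_j(u)\,\Omega_j,\qquad
\widetilde\cD_j\Omega_j=\e^{\ii\gamma}\sin(2u)\,\alpha_j(\gamma-u)\,\Omega_j .
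\end{equation}
For $j=0$ this follows from $1-\beta_1=\e^{\ii(\gamma-a)}\sin\gamma/\sin a$. For the induction, note that $R(u)$ acts on $|{+}{+}\rangle$ by $\sin(\gamma-u)$, and that
\[
R(u)|{+}{-}\rangle=\e^{\ii u}\sin\gamma\,|{+}{-}\rangle+\sin u\,|{-}{+}\rangle .
\]
The eigenvalues on the vacua therefore satisfy
\begin{align*}
\cA_j&=(\sin^2(\gamma-u)-\sin^2t_j)\,\cA_{j-1},\\
\cD_j&=\e^{2\ii u}\sin^2\!\gamma\;\cA_{j-1}+(\sin^2u-\sin^2t_j)\,\cD_{j-1},
\end{align*}
and \eqref{vacuum} follows.

Let $u_1,\dots,u_L\in\C$ be such that $\sin(u_j-u_k)\ne0$ for $j\neq k$ and $\sin(u_j+u_k-\gamma)\ne0$ for all $j,k$. Put $Q(u)=\prod_j\sin(u-u_j)\sin(u+u_j-\gamma)$ and
\begin{equation}\label{TQ}
\lambda(u)=\frac{\sin(2\gamma-2u)\,\alpha_N(u)\,Q(u+\gamma)-\sin(2u)\,\alpha_N(\gamma-u)\,Q(u-\gamma)}{\sin(\gamma-2u)\,Q(u)} .
\end{equation}
We use Sklyanin's theorem \cite{Sk} in its quantum group invariant form \cite{MN,CGJS}. It states that, given the reflection equation and \eqref{vacuum}, if the numerator of \eqref{TQ} vanishes at every $u_j$, then
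\begin{equation}\label{ABA}
\cT(u)\Psi=\lambda(u)\Psi,\qquad \Psi=\cB_N(u_1)\cdots\cB_N(u_L)\,\Omega_N .
\end{equation}

Take a solution of \eqref{BE} and set $u_j=\gamma/2+\ii v_j$. The conditions on the $u_j$ hold. Suppose that all $t_i$ equal $u_0$. At $u=\gamma/2+\ii y$ the ratio of the two terms in the numerator of \eqref{TQ} is then $\e^{-\ii\xi(y)}$, so the numerator vanishes at every $u_j$. Moreover $\alpha_N(\gamma-u_0)=0$, which gives
\begin{equation}\label{lambda0}
\lambda(u_0)=\kappa\,Q(u_0+\gamma)/Q(u_0)=\kappa\,\rho(\bm v).
\end{equation}

\subsection{A factorized Bethe vector}
We keep the same roots and change the inhomogeneities.

\begin{lem}\label{lem:fusion}
If $t_{2j}=u_j$ and $t_{2j-1}=u_j-\gamma$ for $1\le j\le L$, then $\Psi$ is a nonzero multiple of $h_0\otimes\mathsf s^{\otimes L}$. In particular $E\Psi=n^L\Psi\ne0$.
\end{lem}

\begin{proof}
At $u=u_L$ the two leftmost factors of $\cU_N$ are $R_N(0)=\sin\gamma$ and $R_{N-1}(\gamma)=\sin\gamma\;e_{N-1}$. The two rightmost factors are $R_{N-1}(2u_L-\gamma)$ and $R_N(2u_L)$. Using the action of $R$ on $|{+}{-}\rangle$ twice, we find
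\[
\cB_N(u_L)\Omega_N=\e^{-\ii\gamma/2}\sin^2\!\gamma\,\sin(2u_L)\,\bigl(\widetilde\cD_{N-2}(u_L)\Omega_{N-2}\bigr)\otimes\mathsf s .
\]
By \eqref{vacuum} this is a nonzero multiple of $\Omega_{N-2}\otimes\mathsf s$. Indeed, $p_{N-2}(u_L)\ne0$ because the $v_j$ are distinct and positive, and $z+\cos(a-\gamma+2\ii v_L)\ne0$ by \eqref{zcond}.

For $|i-j|=1$ the defining relations give
\[
R_i(y)R_j(y+\gamma)\,e_i=\sin(\gamma+y)\sin(\gamma-y)\,e_je_i .
\]
Apply this with $y=u+u_L-\gamma$ to the two rightmost factors of $\cU_N(u)$, and with $y=u-u_L$ to the two leftmost. For every vector $\psi$ we get
\[
\cB_N(u)(\psi\otimes\mathsf s)=c(u)\,(\cB_{N-2}(u)\psi)\otimes\mathsf s,
\]
where $c(u)$ is the product of the two scalars. At $u=u_j$ both values of $y$ are purely imaginary, so $c(u_j)>0$. Induction on $L$ finishes the proof.
\end{proof}

\subsection{Deformation of the inhomogeneities}
Regard $p_N$ as a monic polynomial of degree $N$ in $\sin^2u$. Let $p^{(0)}$ be the polynomial belonging to Lemma \ref{lem:fusion}, and let $p^{(1)}=(\sin^2u-\sin^2u_0)^N$. The numerator of \eqref{TQ} is linear in $p_N$. It vanishes at every $u_j$ for $p^{(1)}$, by the Bethe equations. It also does so for $p^{(0)}$, since $p^{(0)}(u_j)=p^{(0)}(\gamma-u_j)=0$. Hence \eqref{ABA} holds for all the polynomials
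\[
p^{(\sigma)}=(1-\sigma)p^{(0)}+\sigma p^{(1)},\qquad\sigma\in\C .
\]

The zeros of $p^{(0)}$ in the variable $\sin^2u$ are simple and not real. So the zeros of $p^{(\sigma)}$ are simple and different from $0$ and $1$, except for finitely many $\sigma$. Choose a polygonal path from $\sigma=0$ to $\sigma=1$ that avoids these values before its endpoint. Along it the inhomogeneities of Lemma \ref{lem:fusion} continue to analytic functions $t_i(\sigma)$. At $\sigma=1$ they have limits, which satisfy $\sin^2t_i=\sin^2u_0$.

For small $\sigma$ we have $E\Psi\ne0$ by continuity. Then right multiplication by $\cT(u_0)-\lambda(u_0)$ is not surjective on $W$. For if $E=X(\cT(u_0)-\lambda(u_0))$ with $X\in W$, then \eqref{ABA} would give $E\Psi=0$. Thus the analytic function
\[
\sigma\longmapsto\det\nolimits_W\bigl(\cT(u_0)-\lambda(u_0)\bigr)
\]
vanishes near $0$. It therefore vanishes along the whole path, and by continuity at $\sigma=1$. By Lemma \ref{lem:special} and \eqref{lambda0}, $\rho(\bm v)$ is an eigenvalue of $T$. This proves Proposition \ref{prop:eigen}.

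\end{document}
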